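# Two-dimensional Artin groups have the rapid decay property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every two-dimensional Artin group has the rapid decay property. In particular, so does every Artin group of large type. The proof uses the critical sequences that Holt and Rees introduced to rewrite geodesics. We show that a critical sequence is a CAT(0) geodesic in the Deligne complex. Angle estimates then show that each interval in the Cayley graph is covered by one geodesic and polynomially many dihedral cosets.

## 1. Introduction

Let $S$ be a finite set, with labels $m_{ab}=m_{ba}\in\{2,3,\dots,\infty\}$ for distinct $a,b\in S$. The Artin group $G$ is generated by $S$, with a relation $aba\cdots=bab\cdots$ having $m_{ab}$ letters on each side whenever $m_{ab}<\infty$. It is *two-dimensional* if
$$\frac1{m_{ab}}+\frac1{m_{bc}}+\frac1{m_{ac}}\le 1\quad\text{for all distinct }a,b,c\in S.$$
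This includes the groups of *large type*, in which all labels are at least 3.

A finitely generated group has *rapid decay* (RD) if there are constants $C,e$ such that $\|\lambda(f)\|\le Cr^e\|f\|_2$ for every function $f$ supported in the ball of radius $r\ge1$. Here $\lambda(f)$ is convolution by $f$ on $\ell^2(G)$.

**Previous results.** RD is known for right-angled Artin groups (Chatterji–Ruane [CR]), for braid groups and hence their subgroups (Behrstock–Minsky [BM]), and for certain cubulated Artin groups (Haettel [H]).

Ciobanu, Holt and Rees [CHR] proved RD for large-type groups with no triple of generators labelled $(3,3,m)$, $m<\infty$. They left the remaining large-type groups open, noting that a key proposition of theirs is false in all of them.

Hagen, Martin and Sisto [HMS] proved that large-type groups with no $(3,3,3)$ triple are hierarchically hyperbolic, which implies RD [BHS, Bo]. Their theorem excludes both Euclidean triples and the label 2. We remove both restrictions.

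**Theorem A.** *Every two-dimensional Artin group has rapid decay.*

To my knowledge this is new already for the groups on four or more generators with all labels 3, and for the affine group of type $\widetilde G_2$.

By Lafforgue's theorem ([L]; see [CHR, §2]), a group with RD that acts properly and cocompactly by isometries on a CAT(0) space satisfies the Baum–Connes conjecture without coefficients. This gives the following.

**Corollary B.** *Every two-dimensional Artin group that is a CAT(0) group satisfies the Baum–Connes conjecture without coefficients.*

This applies to the large-type groups shown to be CAT(0) by Brady and McCammond [BMc], and so removes the $(3,3,m)$ hypothesis from [CHR, Corollary 1.2].

**Method.** Holt and Rees [HR] control geodesics in large-type groups by *critical sequences*. These are chains of two-generator rewrites in which each rewrite passes one letter to the next. Such rewriting was extended in [B+] to a class containing all two-dimensional groups.

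In §§3–4 we construct critical sequences geometrically and show that they are geodesics of the Deligne complex. In §5 we count them. In §6 we show that a triangle in $G$ either has a coset as its centre or contains a disc that is flat outside boundedly many points. In the second case, almost all of the information in the disc travels along walls from one side to another. Section 7 deduces RD.

## 2. Preliminaries

Fix a two-dimensional Artin group $G$ with word metric $d$, and put
$$I(x,y)=\{v\in G: d(x,v)+d(v,y)=d(x,y)\}.$$
The exponent sum shows that the Cayley graph is bipartite and that positive words are geodesic.

Let $M$ be the maximum, and $N$ the least common multiple, of the finite labels. If there are none, take $M=N=2$. "Bounded" means bounded in terms of $G$ and $S$ only. Likewise $\mathrm{poly}(r)$ denotes a bound $Cr^e$ with $C,e$ depending only on $G$ and $S$.

A *chamber* is a singleton $\{g\}$. A *panel* is a coset $g\langle a\rangle$ with $a\in S$. A *residue* is a coset $R=g\langle a,b\rangle$ with $m(R):=m_{ab}<\infty$.

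We use four known results.

**(F1)** For $T\subset S$, the subgroup $\langle T\rangle$ is the Artin group on $T$ [vdL], and it is convex in the Cayley graph [CP].

**(F2)** ([MM]; see [HR, §2].) Let $w$ be a freely reduced word in $a,b$, with $m=m_{ab}<\infty$. Let $p(w)$ be the minimum of $m$ and the length of the longest positive alternating subword. Define $n(w)$ in the same way using negative subwords. Then $w$ is geodesic if and only if $p(w)+n(w)\le m$. If $p(w)+n(w)<m$, it is the unique geodesic for its element.

**(F3)** [CD, Proposition 4.4.5] Let $D$ be the Deligne complex: the order complex of the set of chambers, panels and residues under inclusion. Make each triangle $\{g\}\subset P\subset R$ Euclidean, with angle $\pi/2$ at $P$, angle $\pi/(2m(R))$ at $R$, and chamber–panel edge of length 1. Then $D$ is CAT(0).

**(F4)** The groups $\langle a\rangle$ and $\langle a,b\rangle$ have RD ([J]; see [CHR, §1]).

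We use standard CAT(0) geometry [BH]. Links have girth at least $2\pi$, and local geodesics are geodesics. The angle between two directions is the minimum of $\pi$ and their distance in the link. We write $[p,q]$ for a geodesic of $D$ and call it a *$D$-geodesic*.

The link of a panel is the complete bipartite graph on its chambers and the residues containing it, with edges of length $\pi/2$. The link of a residue $R$ is the graph whose vertices are the panels in $R$ and whose edges are the elements of $R$. These edges have length $\pi/m(R)$. Along an immersed path in this link, successive elements differ by nonzero powers of the two generators in turn.

Let $W\subset D$ be the graph spanned by the panels and residues. A *syllable* of a word is a maximal subword that is a power of one generator.

**Lemma 1.** *In $\langle a,b\rangle$, with $m=m_{ab}<\infty$, the following hold.*

*(a) A freely reduced word with at most $m$ syllables is geodesic. With fewer than $m$ syllables it is the unique geodesic for its element.*

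*(b) For each element $g$ and panel $P$, there is $p\in P$ with $p\in I(g,v)$ for all $v\in P$.*

*(c) Let $u$ be a nonempty word and $s,t$ letters. If $s^{-1}u$ and $ut$ are geodesic but $s^{-1}ut$ is not, then $u$ is the unique geodesic for its element.*

*(d) If $a^{k_1}b^{k_2}\cdots b^{k_{2m}}=1$ with all $k_i\ne0$, then $k_{i+m}=-k_i$ for $1\le i\le m$.*

Compare [AS] for (a) and [Cr] for (d).

*Proof.* (a) The number of syllables is at least $p+n$.

(b) Repeating the last letter of a geodesic word changes neither $p$ nor $n$. So $d(g,\cdot)$, which changes by $\pm1$ along the line $P$, has no local maximum there. Take the point where it is least.

(c) Suppose $p(u)+n(u)=m$. Then $p$ and $n$ take the same values on $u$, $s^{-1}u$ and $ut$. One of them is larger on the freely reduced word $s^{-1}ut$. This forces the whole word to be alternating and of one sign. It is then geodesic, a contradiction.

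(d) The case $m=2$ is clear, so let $m\ge3$ and read the word cyclically. Any $m$ consecutive syllables, and the inverse of the other $m$, are distinct words for the same element. Both are geodesic by (a), so they have equal length. Comparing two consecutive cuts gives $|k_i|=|k_{i+m}|$.

By (F2), any $m$ consecutive syllables have $p+n=m$. So among them the syllables of each sign are consecutive. Both signs occur in the cyclic word, since $\sum k_i=0$. Hence each maximal run of one sign has at least $m-1$ syllables. As $4(m-1)>2m$, there are exactly two runs. Each is geodesic and represents the inverse of the other, so by (a) neither has $m-1$ syllables. Both therefore have $m$. ∎

## 3. Tight diagrams and gates

An edge path $V_0,\dots,V_n$ in $D$ *carries* a pair $(u,v)$ if there are points $u=u_0,u_1,\dots,u_{n+1}=v$, in this order on a geodesic of the Cayley graph, with $u_i,u_{i+1}\in V_i$. We call these points *markers*; repetitions are allowed.

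If $u\in U$ and $v\in V$, some path from $U$ to $V$ carries $(u,v)$: follow the chambers and panels of a geodesic.

The following moves on a path preserve every pair that it carries.

**(M1)** Delete a closed subpath.

**(M2)** If an edge has a chamber as an endpoint, replace it by the other two edges of a triangle containing it. The marker of that edge belongs to all three cosets.

**(M3)** Suppose $P,R,P'$ is a subpath, and the panels $P,P'$ are joined in the link of the residue $R$ by an immersed path with edges $t_1,\dots,t_j$, where $1\le j<m(R)$. Replace $P,R,P'$ by the corresponding path $P,\{t_1\},\dots,\{t_j\},P'$ of panels and chambers.

To justify (M3), let $u\in P$ and $u'\in P'$ be the two markers in $R$. The route $u,t_1,\dots,t_j,u'$ spells a freely reduced word with at most $j+1\le m(R)$ syllables. It is geodesic by Lemma 1(a) and (F1).

We use disc diagrams as in [MW]. Every closed edge path in $D$ bounds one. A diagram of least area is *reduced*: two triangles sharing an edge have distinct images, so links immerse. Vertices of a diagram inherit their kinds, and triangles their metrics, from $D$.

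A *tight triangle* for $(x,y,z)\in G^3$ is a reduced diagram $\Sigma\to D$, homeomorphic to a closed disc, with the following properties.

1. Its boundary maps into $W$. Three residue vertices, the *corners*, divide the boundary into three *sides*. These map to subpaths of paths carrying $(x,y)$, $(y,z)$ and $(z,x)$.
2. The angle is at least $2\pi$ at each interior vertex and at least $\pi$ at each boundary vertex other than a corner. The sum of the excesses over these bounds is less than $\pi$.

**Lemma 2.** *(a) Let $U,V$ be vertices of $D$, with $u,\bar u\in U$ and $v,\bar v\in V$. Then some path from $U$ to $V$ carries both $(u,v)$ and $(\bar u,\bar v)$.*

*(b) For $x,y,z\in G$, either some vertex of $D$, viewed as a coset, meets each of $I(x,y)$, $I(y,z)$, $I(z,x)$, or there is a tight triangle for $(x,y,z)$.*

*Proof.* In (a), consider a path $c_1$ from $U$ to $V$ carrying $(u,v)$ and a path $c_2$ back carrying $(\bar v,\bar u)$. In (b), consider paths $c_1,c_2,c_3$ joining the chambers $\{x\},\{y\},\{z\}$ cyclically and carrying the three pairs. Let $k\in\{2,3\}$ be the number of paths.

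Choose the paths, and a diagram $E$ bounded by their concatenation, to minimize first the area and then the boundary length. Then $E$ is reduced. No $c_i$ visits a vertex of $E$ twice, since otherwise (M1) deletes a closed subpath together with the subdiagram it bounds.

If $E$ is a tree, then $c_2$ is the reverse of $c_1$ in (a), and the three paths share a vertex in (b). This gives the conclusion.

Otherwise let $\Sigma$ be a disc component of $E$. Call a vertex of $\partial\Sigma$ a corner unless its two edges in $\partial\Sigma$ are consecutive edges of one $c_i$. At a corner, the boundary cycle of $E$ makes a closed excursion, possibly trivial. This excursion contains one of the $k$ break points between the paths. So there are at most $k$ corners.

No edge of $\partial\Sigma$ has a chamber as an endpoint, since (M2) would remove a triangle. The angle at a boundary panel is therefore a positive multiple of $\pi$. The angle at a boundary residue that is not a corner is at least $\pi$, since otherwise (M3) would remove its open star. Interior angles are at least $2\pi$ because links immerse.

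Let $\alpha_i>0$ be the corner angles. The Gauss–Bonnet formula gives
$$\sum_i(\pi-\alpha_i)=2\pi+\text{total excess}.$$
So there are three corners, and $k=3$. Each corner accounts for one break point, so the three arcs between corners lie in $c_1,c_2,c_3$ respectively. Moreover $\alpha_1+\alpha_2+\alpha_3+\text{total excess}=\pi$. Hence the corners are residues and $\Sigma$ is tight. ∎

**Proposition 3 (gates).** *For each vertex $V$ of $D$ and each $x\in G$, there is a unique point $\mathrm{pr}_V(x)\in V$ that lies in $I(x,v)$ for all $v\in V$.*

*Proof.* Let $\bar v\in V$ be nearest to $x$, and let $v\in V$. Choose a path $\{x\}=V_0,\dots,V_n=V$ carrying $(x,v)$ and $(x,\bar v)$, with markers $u_i$ and $\bar u_i$.

We construct points $g_i\in V_i\cap I(x,u_i)\cap I(x,\bar u_i)$, starting with $g_0=x$. If $V_{i-1}\subset V_i$, put $g_i=g_{i-1}$. If $V_i$ is a chamber, take its element. Otherwise $V_i$ is a panel in the residue $V_{i-1}$, and we apply Lemma 1(b) to $g_{i-1}$.

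By the choice of $\bar v$ we get $g_n=\bar v$. So $\bar v\in I(x,v)$. Uniqueness is clear. ∎

We call $\mathrm{pr}_V(x)$ the *gate* of $x$ in $V$. Call two oriented Cayley graph edges $(w,w')$ and $(g,g')$ *parallel* if, for some $\ell$,
$$d(w,g)=d(w',g')=\ell,\qquad d(w,g')=d(w',g)=\ell+1.$$

Gates have the following standard properties. Write $x',y'$ for the gates of $x,y$ in $V$.

**(G1)** $d(x',y')\le d(x,y)$.

**(G2)** If $V$ meets $I(x,y)$, then $x,x',y',y$ lie in this order on a geodesic, and $V\cap I(x,y)=I(x',y')$.

**(G3)** If $x,y$ are adjacent and $x'\ne y'$, then $(x',y')$ is an edge parallel to $(x,y)$.

Indeed, (G1) and (G3) follow from $d(x,x')+d(x',y')=d(x,y')\le d(x,y)+d(y,y')$ and the symmetric inequality. Property (G2) follows from the definition and the convexity of $V$.

## 4. Critical sequences are geodesics of the Deligne complex

**Proposition 4.** *Let $(w,w')$ and $(g,g')$ be parallel edges.*

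*(a) The $D$-geodesic between their panels is an edge path $P_0,R_1,P_1,\dots,R_k,P_k$ in $W$.*

*(b) Each $P_i$ meets $I(w,g)$ in one point $a_i$ and meets $I(w',g')$ in one adjacent point $a_i'$. The points $w=a_0,\dots,a_k=g$ are distinct and lie in this order on a geodesic.*

*(c) Each $R_i\cap I(w,g)$ is the vertex set of a single geodesic.*

*(d) For $1\le i\le k$, the points $w,a_{i-1},a_i',g'$ lie in this order on a geodesic, and there are two distinct geodesics from $a_{i-1}$ to $a_i'$.*

*Proof.* The intervals $I(w,g)$ and $I(w',g')$ are disjoint, because a common point would give $d(w,g')+d(w',g)\le2\ell$.

By Lemma 2(a), some path between the two panels carries both $(w,g)$ and $(w',g')$. No such path contains a chamber. Take a shortest one. It has no repeated vertex by (M1), and (M3) cannot be applied to it. So it makes an angle $\pi$ at each inner vertex. This proves (a), and shows that consecutive panels are disjoint.

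Let $V$ be a vertex of this path, and let $p,p',q,q'$ be the gates of $w,w',g,g'$ in $V$. By (G2) and disjointness, $p\ne p'$ and $q\ne q'$. By (G3), $(p,p')$ and $(q,q')$ are edges, with $d(w,p)=d(w',p')$ and $d(g,q)=d(g',q')$. The coset $V$ also meets $I(w,g')$ and $I(w',g)$, since both contain $I(w,g)$. Applying (G2) to all four intervals shows that $(p,p')$ and $(q,q')$ are parallel.

If $V$ is a panel, these two edges coincide. This gives (b), since the $a_i$ must be the markers. If $V=R_i$, then $I(p,q)$ contains the distinct points $a_{i-1},a_i$, and Lemma 1(c) gives (c).

Finally, $a_j'=\mathrm{pr}_{P_j}(g')$ for all $j$. So both routes
$$w,\ a_{i-1},\ a_i,\ a_i',\ g'\qquad\text{and}\qquad w,\ a_{i-1},\ a_{i-1}',\ a_i',\ g'$$
are geodesic. The first leaves $a_{i-1}$ inside $I(w,g)$ and the second does not. This gives (d). ∎

We call this configuration the *ladder* from $(w,w')$ to $(g,g')$. The geodesic through $a_0,\dots,a_k$ is its *rail*. Each edge of the rail lies in some $R_i$ and in no $P_j$.

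Let $u_i$ and $u_i'$ be the geodesic words from $a_{i-1}$ to $a_i$ and from $a_{i-1}'$ to $a_i'$, and put $s_i=a_i^{-1}a_i'$. The two-generator rewrites $s_{i-1}u_i'\to u_is_i$ pass one letter along the word. By [HR, Lemma 2.3] they are $\tau$-moves, so a ladder is the geometric form of a Holt–Rees critical sequence.

Ladders allow us to read gates from directions in $D$. For $p\in D$, let $C(p)$ be the smallest coset among the vertices of the open simplex containing $p$. Then $C(p')\subset C(p)$ for all $p'$ near $p$.

**Lemma 5.** *Let $o\ne p$ be points of $D$, and let $V=C(o)$. Let $U=C(o')$ for $o'\in(o,p]$ close to $o$. Then $\mathrm{pr}_V(C(p))\subset U$.*

*Proof.* We may assume $U\ne V$. Then either $V$ is a panel and $[o,p]$ leaves $W$ immediately, or $o$ is the residue vertex $V$.

The union of the cosets $C(q)$, for $q\in(o,p]$, contains $U$. It is connected by Cayley graph edges that each lie in some $C(q)$. So it suffices to show the following: if an edge $(g,g')$ in $C(q)$ has distinct gates $w,w'$ in $V$, then $w,w'\in U$.

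By (G3) there is a ladder $P_0,\dots,P_k$ from $(w,w')$ to $(g,g')$. The point $o$ is $P_0$ or lies on an edge of $W$ at $P_0$. The same holds for $q$ and $P_k$. Join $o$ to $q$ through the ladder and cancel any backtracking. The result is a local geodesic, since distinct edges of $W$ at a panel make an angle $\pi$. So it is $[o,q]$, and $[o,q]\subset W$.

This is impossible if $V$ is a panel. If $V$ is a residue, then it is not $R_1$, because $a_1$ is closer to $g$ than the gate $w$ is. So $[o,q]$ starts along the edge from $V$ to $P_0$. Hence $U=P_0$, which contains $w$ and $w'$. ∎

**Lemma 6.** *Let $R$ be a residue, let $U,V\ne R$ be vertices of $D$, and let $u\in U$, $v\in V$. Suppose $\angle_R(U,V)<j\pi/m(R)$, where $1\le j\le m(R)$. Then $\mathrm{pr}_R(u)$ and $\mathrm{pr}_R(v)$ are joined by a geodesic word with at most $j$ syllables.*

*Proof.* The shortest path in the link between the two directions contains at most $j$ panels. By Lemma 5, each gate belongs to the panel or chamber at the corresponding end of this path. Each panel on the path contributes at most one syllable. Now apply Lemma 1(a). ∎

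A ladder from $(w,w')$ to $(g,g')$ *points to* $t\in G$ if $g'\in I(w,t)$.

**Lemma 7.** *Suppose a ladder points to $t$, and let $T$ be a chamber or panel containing $t$. Let $O\ne T$ be a vertex of $D$ such that $[O,R_j]$ contains $P_{j-1}$. Then*
$$\angle_O(R_j,T)<\pi/m(R_j).$$

*Proof.* Put $m=m(R_j)$. The two geodesics in Proposition 4(d) extend to distinct geodesics from $a_{j-1}$ to $\mathrm{pr}_{R_j}(t)$. By Lemma 1(a), no geodesic word with fewer than $m$ syllables joins these points. Lemma 6 gives
$$\angle_{R_j}(O,T)=\angle_{R_j}(P_{j-1},T)\ge\pi-\pi/m.$$

Consider the comparison triangle for $O,R_j,T$. If its angle at $T$ is positive, its other two angles sum to less than $\pi$, and the claim follows. Otherwise those two angles are $0$ and $\pi$. The angle $\pi$ must be at $R_j$, so $\angle_O(R_j,T)=0$. ∎

## 5. Covering intervals

Intervals in $G$ can have exponentially many elements, already in dihedral Artin groups. We therefore count residues.

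**Lemma 8.** *Fix an edge $(w,w')$ and an element $t$ with $d(w,t)\le r$. At most $\mathrm{poly}(r)$ residues occur in ladders that start at $(w,w')$ and point to $t$.*

*Proof.* Put $T=\{t\}$ and $m_i=m(R_i)$. We count the possible sequences $P_0,R_1,\dots,P_{k-1},R_k$. Note that $k\le r$.

By Lemma 7, $\angle_{P_{i-1}}(R_i,T)<\pi/2$. Distinct residues make an angle $\pi$ at $P_{i-1}$. So $P_{i-1}$ determines $R_i$.

For $1\le i<k$, put $\theta_i=\angle_{R_i}(P_i,T)$. By Lemma 7,
$$\theta_i<\pi/m_j\quad\text{for all }j>i. \tag{1}$$
Call $i$ *exceptional* if $m_i>m_j$ for all $j>i$, or if $i$ is the first index with $\theta_i>0$. There are at most $M$ exceptional indices. Fix $k$ and these indices, at a cost of $\mathrm{poly}(r)$ choices.

Suppose $i$ is exceptional. By (1) and Lemma 6, $a_i$ differs from $\mathrm{pr}_{R_i}(t)$ by a word of length at most $r$ with at most $M$ syllables. So, given $R_i$, there are $\mathrm{poly}(r)$ choices for $P_i$.

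Suppose $i$ is not exceptional. We claim that $P_{i-1}$ and $R_i$ determine $P_i$. Let $\xi$ be the direction of $T$ in the link of $R_i$. By (1), the distance from $\xi$ to $P_i$ is less than the edge length $\pi/m_i$. So if $\xi$ is a vertex of the link, it is $P_i$.

Otherwise $\xi$ lies inside an edge with endpoint $P_i$, and $\theta_i>0$. Then $\theta_h>0$ for some $h<i$. The triangle $R_h,R_i,T$ gives
$$\angle_{R_i}(P_{i-1},T)\le\pi-\theta_h<\pi.$$
The link distance from $P_{i-1}$ to $P_i$ is at least $\pi$. So a shortest path from $P_{i-1}$ to $\xi$ enters the edge through its other endpoint. Thus $P_i$ is the endpoint farther from $P_{i-1}$. This proves the claim, and the lemma. ∎

**Proposition 9.** *Let $\gamma$ be a geodesic from $x$ to $y$ of length at most $r$. There is a set of at most $\mathrm{poly}(r)$ residues that, together with $\gamma$, covers $I(x,y)$.*

*Proof.* We first show:

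$(*)$ If $\eta$ is a geodesic from $s$ to $t$ and $v\in I(s,t)$ is not on $\eta$, then there is a ladder with $k\ge1$ that points to $t$, runs from an edge $(w,w')$ of $\eta$ to an edge $(g,g')$, and has $v\in I(w,g)$.

Let $w$ be the last vertex of $\eta$ with $v\in I(w,t)$, and let $w'$ be the next vertex. On a geodesic from $v$ to $t$, choose an edge $(g,g')$ with $g\notin I(w',t)$ and $g'\in I(w',t)$. Put $\ell=d(w,g)$. Then $d(w,g')=\ell+1$ and $d(w',g')=\ell$. Also $d(w',g)=\ell\pm1$, and the value $\ell-1$ would put $g$ in $I(w',t)$. So the two edges are parallel. If $k=0$, then $w=g=v$, which is excluded. This proves $(*)$.

Let $v\in I(x,y)$ lie off $\gamma$. Apply $(*)$ to $\gamma$ to obtain a first ladder.

Now suppose we have a ladder $\Lambda=(P_0,R_1,\dots,P_k)$ from $(w,w')$ to $(g,g')$, with $v\in I(w,g)$. If $v$ is on the rail, then $v$ lies in a residue of $\Lambda$ and we stop. Otherwise apply $(*)$ to the reversed rail. This gives a new ladder $\widetilde\Lambda$ pointing to $w$. Its starting edge $(\tilde w,\tilde w')$ lies in some $R=R_i$, and the panel $Q$ of this edge is not $P_{i-1}$.

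The first residue of $\widetilde\Lambda$ is not $R$. Otherwise Proposition 4(d) would give two distinct geodesics with the same endpoints in $R\cap I(w,g)$, contradicting Proposition 4(c). So the edge from $R$ to $Q$, followed by $\widetilde\Lambda$, is a $D$-geodesic.

Apply Lemma 7 to $\widetilde\Lambda$ with $O=R$ and $T=P_0$. For every residue $\widetilde R$ of $\widetilde\Lambda$ we get
$$\frac{\pi}{m(R)}\le\angle_R(Q,P_{i-1})=\angle_R(\widetilde R,P_0)<\frac{\pi}{m(\widetilde R)}. \tag{2}$$

This has two consequences. First, the largest label in the ladder strictly decreases, so the process stops after at most $M$ ladders. Second, by Lemma 6, $\tilde w$ differs from $\mathrm{pr}_R(w)$ by a geodesic word with at most $M$ syllables. The successive intervals are nested, so all lengths involved are at most $r$.

At each stage, record the starting edge of the ladder and the element it points to. There are at most $r$ possible records at the first stage. Given a record, Lemma 8 leaves $\mathrm{poly}(r)$ possibilities for $R$. Given also $R$, there are $\mathrm{poly}(r)$ possibilities for the next record. So only $\mathrm{poly}(r)$ residues occur over all stages and all $v$. ∎

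## 6. Triangles

Fix $r\ge1$. In this section, all pairs $(x,y)$ and triples $(x,y,z)$ have pairwise distances at most $r$.

Call $u,v\in G$ *$k$-near* if $u^{-1}v$ is a product of at most $k$ elements $a^j$ with $a\in S$ and $|j|\le2r$. For bounded $k$, each element is $k$-near at most $\mathrm{poly}(r)$ elements.

The next lemma is an analogue of Behrstock's inequality for subsurface projections.

**Lemma 10.** *Let $R\ne R'$ be residues. Let $v\in R$ and $v'\in R'$ be $k$-near, and both within distance $r$ of $x$. Then $\mathrm{pr}_R(x)$ is $(k+M)$-near $v$, or $\mathrm{pr}_{R'}(x)$ is $(k+M)$-near $v'$.*

*Proof.* In the triangle $\{x\},R,R'$, one of the angles at $R$ and $R'$ is less than $\pi$. Say it is the angle at $R$. By Lemma 6 and (G1), $\mathrm{pr}_R(x)$ is $M$-near $\mathrm{pr}_R(v')$. By Lemma 5, $\mathrm{pr}_R$ maps each panel into a panel. So, by (G1), $\mathrm{pr}_R(v')$ is $k$-near $\mathrm{pr}_R(v)=v$. ∎

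### Centred triples

For each pair $(x,y)$, choose a geodesic and a set $\mathcal L(x,y)$ of residues as in Proposition 9, equivariantly under left translation. Take the union of the choices for $(x,y)$ and $(y,x)$ to make them symmetric.

The *landmarks* of the pair are the vertices of the chosen geodesics, together with the gates of $x$ and $y$ in the members of $\mathcal L(x,y)$. Every point of $I(x,y)$ is a landmark or lies in a member of $\mathcal L(x,y)$.

Let $\rho$ be an integer at least twice the longest edge length in $D$. Two cosets that intersect are then within distance $\rho$ in $D$. Put
$$L=N(\rho+2),\qquad K=2M(L+1).$$

Let $H(x,y)$ consist of $\mathcal L(x,y)$ and all vertices of $D$ that contain a point $(2K+M)$-near a landmark of $(x,y)$. These sets are equivariant and symmetric, and
$$|H(x,y)|\le\mathrm{poly}(r). \tag{3}$$
Call $(x,y,z)$ *centred* if $H(x,y)\cap H(y,z)\cap H(z,x)\ne\emptyset$.

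**Lemma 11.** *The triple $(x,y,z)$ is centred in each of the following cases.*

*(a) There are pairwise $K$-near points $v_1\in I(x,y)$, $v_2\in I(y,z)$, $v_3\in I(z,x)$.*

*(b) Some vertex $V$ of $D$ meets all three intervals.*

*Proof.* (a) If each $v_i$ is $(K+M)$-near a landmark of its own pair, then $\{v_1\}$ belongs to all three sets $H$.

Otherwise suppose $v_1$ is not. Then $v_1\in R$ for some $R\in\mathcal L(x,y)$. If $v_3$ is $(K+M)$-near a landmark of $(z,x)$, then $R\in H(z,x)$ by definition. If not, then $v_3\in R'$ for some $R'\in\mathcal L(z,x)$, and Lemma 10 forces $R'=R$. In both cases $R\in H(z,x)$. The same argument at $y$ gives $R\in H(y,z)$.

(b) Let $x',y',z'$ be the gates in $V$. By (G2), $x'\in I(x,y)\cap I(x,z)$, and similarly for $y'$ and $z'$.

If $V$ is a chamber or a panel, one gate lies between the other two. It then lies in all three intervals, and (a) applies. Part (a) also applies if two of the gates are $M$-near.

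In the remaining case we show $V\in H(x,y)$; the other two pairs are symmetric. This is clear if $x'$ is a landmark or $V\in\mathcal L(x,y)$. Otherwise $x'\in R$ for some $R\in\mathcal L(x,y)$ with $R\ne V$. Apply Lemma 10 with base point $y$ and $v=v'=x'$. Since $y'$ is not $M$-near $x'$, the landmark $\mathrm{pr}_R(y)$ is. ∎

### The structure of a tight triangle

Now suppose $(x,y,z)$ is not centred. By Lemmas 2(b) and 11(b), it has a tight triangle $\Sigma$. The disc $\Sigma$ is CAT(0), and its sides are geodesics in $\Sigma$. Choose a marker in each boundary panel. Any two of these markers are within distance $2r$.

Call a vertex other than a corner *singular* if its excess is positive, and *regular* otherwise. The excess at a panel is a multiple of $\pi$, hence zero. Every other excess is a multiple of $\pi/N$. So there are fewer than $N$ singular vertices. All vertices have bounded degree.

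Each panel vertex of $\Sigma$ lies on exactly two panel–residue edges. These form a straight *segment*. The segments divide $\Sigma$ into *tiles*, which are the closed stars of the chamber vertices. Each tile has an associated element of $G$, and each segment has an associated generator. A tile is called singular or regular according to its central vertex.

A regular tile is a Euclidean polygon of inradius 1 with angles of the form $\pi/m$. So it is a square, or a triangle of type $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Two regular tiles sharing a segment have the same angles at its ends, and hence are mirror images.

If two tiles share a segment with generator $a$, their elements $u,u'$ satisfy $u^{-1}u'=a^j$ with $j\ne0$. Call $a^j$ the *weight* of the segment, crossed from $u$ to $u'$.

**Lemma 12.**

*(a) Every weight $a^j$ has $|j|\le2r$. The element of the tile at a boundary panel is $1$-near the marker of that panel.*

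*(b) A subpath of a side with no singular inner vertex maps to a $D$-geodesic.*

*(c) Each side has more than $L$ and at most $r+N$ panels.*

*(d) For some bounded $k$, the element of every tile meeting the side $xy$ is $k$-near a landmark of $(x,y)$. The same holds for the other sides.*

*Proof.* (a) Consider a tile with element $u$ and one of its panels $P$. Start at an interior point of a panel–residue edge at $P$, and follow a straight line into the tile. Choose a direction that never meets a vertex; this excludes only countably many directions.

Since $\Sigma$ is compact and CAT(0), the line reaches the interior of a boundary edge. Its image is a $D$-geodesic, because the diagram is reduced. By Lemma 5, $u=\mathrm{pr}_P(w)$, where $w$ is the marker of the panel on that boundary edge. Both assertions now follow from (G1).

(b) At a regular boundary vertex, the link in $\Sigma$ maps to an immersed path of length $\pi$. In a graph of girth at least $2\pi$, such a path is shortest.

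(c) The two panels next to a regular boundary residue are disjoint, so their markers are distinct. The markers of a side lie in order on a geodesic of length at most $r$. This gives the upper bound.

Each boundary angle is less than $2\pi$, so each boundary vertex lies in fewer than $2M$ tiles. By (a), the markers of consecutive boundary panels are $2M$-near, including across a corner. If a side had at most $L$ panels, there would be pairwise $K$-near markers on the three sides. This contradicts Lemma 11(a).

(d) Consider $L$ consecutive panels on the side $xy$. Suppose none of their markers is $3M$-near a landmark. Then each marker lies in a member of $\mathcal L(x,y)$. By Lemma 10, consecutive members coincide. So all $L$ panels meet one residue, and any two are within $2\rho$ in $D$.

However, among these panels there are $\rho+2$ consecutive ones with no singular vertex between them. Edges of $W$ have length at least 1. By (b), the first and last of these panels are more than $2\rho$ apart, a contradiction.

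So every block of $L$ consecutive panels has a marker $3M$-near a landmark. Part (a) and the bound on vertex degrees finish the proof. ∎

### Walls and types

A *wall* is a maximal path of interior segments that continues straight through regular interior residue vertices. It is a geodesic in $\Sigma$. Each of its ends is a boundary vertex or a singular vertex. Its two ends cannot lie on the same side, by uniqueness of geodesics.

Going once around a regular interior residue with label $m$ spells a relation with $2m$ syllables. By Lemma 1(d), the exponent of the weight is constant along a wall, when the wall is always crossed in the same direction. The generator changes only at vertices with odd label, and no tile at such a vertex is a square. Therefore:

$(\dagger)$ Once the generators on the segments of all non-square tiles are known, the weight of any one segment of a wall determines all weights along that wall.

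Here singular tiles count as non-square. Call a wall *special* if it ends at a corner or a singular vertex, or if it contains a segment of a singular tile. There are boundedly many special walls. Every other wall joins two different sides.

The *type* of $\Sigma$ is the isomorphism class of the following data:

- the metric triangulated disc, with the kinds of its vertices and its ordered corners;
- the generators on the segments of non-square tiles;
- the weights along special walls.

**Lemma 13.** *At most $\mathrm{poly}(r)$ types occur.*

*Proof.* By Lemma 12(c), the perimeter of $\Sigma$ is $O(r)$. Every point of $\Sigma$ lies on a geodesic joining boundary points, so the diameter is also $O(r)$.

Cut $\Sigma$ along the special walls. Two distinct walls meet in at most one point, since they are geodesics with no common segment. So we obtain boundedly many pieces, glued along boundedly many arcs.

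Each singular tile is a piece, and has boundedly many possible shapes. Every other piece is flat, with boundary angles at most $\pi$. Indeed, all interior segments at a singular vertex or corner have been cut, and a wall through a regular interior vertex has angle $\pi$ on both sides. Such a piece maps locally isometrically to the CAT(0) disc $\Sigma$. It therefore embeds as a convex subset [BH, II.4.14], and is a convex Euclidean polygon.

Adjacent regular tiles are mirror images. So this polygon is a union of tiles in one of four fixed reflection tilings of the plane. It has at most twelve sides, each of length $O(r)$. There are thus $\mathrm{poly}(r)$ possibilities for each piece. Specifying the endpoints of the gluing arcs costs another $\mathrm{poly}(r)$ choices.

In a piece tiled by triangles, the generators on one tile determine those on its neighbours, through the two residues at the ends of the shared segment. So there are boundedly many choices for the generators on non-square tiles. By $(\dagger)$ and Lemma 12(a), each special wall contributes $O(r)$ further choices. ∎

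For each type $\theta$, fix a model disc. In it, fix a tile at each corner, and a segment with a crossing direction on each wall. Identify each tight triangle of type $\theta$ with this model.

Let $u_x$ be the element of the chosen tile at the corner between the sides $zx$ and $xy$. Define the *corner data*
$$\alpha_x=\bigl(x^{-1}u_x,\ \text{the weights of the chosen segments on the non-special walls joining } zx \text{ to } xy\bigr).$$
Define $\alpha_y$ and $\alpha_z$ in the same way. These data are invariant under left translation.

**Proposition 14.** *Fix a type $\theta$.*

*(a) The data $(\alpha_x,\alpha_y,\alpha_z)$ determine $(x,y,z)$ up to left translation.*

*(b) Given $x^{-1}y$, there are at most $\mathrm{poly}(r)$ possibilities for $(\alpha_x,\alpha_y)$. The same holds for the other two sides.*

*Proof.* (a) Normalize $x=1$. By $(\dagger)$, the type and the corner data determine all weights. Starting from $u_x$, we recover the element of every tile. Then $u_y,\alpha_y$ give $y$, and $u_z,\alpha_z$ give $z$.

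(b) By equivariance we may fix $x$ and $y$. Consider the two corners of the side $xy$ and the singular vertices on it. Choose the elements of all tiles at these vertices, and the images of the adjacent boundary panels. By Lemma 12(d), there are $\mathrm{poly}(r)$ choices in total.

Between two consecutive such vertices, the side runs from one known panel to another. By Lemma 12(b), its image is the unique $D$-geodesic between them.

Move along this geodesic, starting from the known first tile. At each regular residue, the tiles give an immersed path of length $\pi$ in the link. Its endpoints and its first edge are known. Two distinct such paths would produce a cycle of length less than $2\pi$. So the path is determined, and its last edge gives the first tile at the next residue.

We have now determined the elements of all tiles meeting the side $xy$. These give $x^{-1}u_x$, $y^{-1}u_y$, and one weight on every wall ending on this side. By $(\dagger)$ they determine $\alpha_x$ and $\alpha_y$. ∎

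## 7. Proof of Theorem A

Let $f_1,f_2,f_3$ be nonnegative functions supported in the ball of radius $r$. We first prove
$$\sum_{x=1;\ y,z\in G} f_1(x^{-1}y)\,f_2(y^{-1}z)\,f_3(z^{-1}x)\le\mathrm{poly}(r)\prod_{i=1}^3\|f_i\|_2. \tag{4}$$
Only triples with pairwise distances at most $r$ contribute. We use the following consequence of the Cauchy–Schwarz inequality, valid for nonnegative arrays:
$$\sum_{\alpha,\beta,\gamma}F_1(\alpha,\beta)F_2(\beta,\gamma)F_3(\gamma,\alpha)\le\|F_1\|_2\|F_2\|_2\|F_3\|_2. \tag{5}$$

**Centred triples.** This step follows the scheme used by Druţu and Sapir [DS] for relatively hyperbolic groups.

For each centred triple, choose a coset $V$ in all three sets $H$. It suffices to treat the triples for which $V$ is a coset of one fixed subgroup $A$, since there are boundedly many such subgroups. Let $x',y',z'$ be the gates in $V$, and put
$$\alpha=x^{-1}x',\qquad\beta=y^{-1}y',\qquad\gamma=z^{-1}z'.$$
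Then
$$x^{-1}y=\alpha s_1\beta^{-1},\qquad y^{-1}z=\beta s_2\gamma^{-1},\qquad z^{-1}x=\gamma s_3\alpha^{-1},$$
with $s_i\in A$ and $s_1s_2s_3=1$. These data determine the triple.

For $\alpha,\beta\in G$, define a function $f_i^{\alpha\beta}$ on $A$ as follows. Given $s\in A$, put $g=\alpha s\beta^{-1}$. Set $f_i^{\alpha\beta}(s)=f_i(g)$ if $d(1,g)\le r$, the coset $\alpha A$ belongs to $H(1,g)$, and the gates of $1$ and $g$ in it are $\alpha$ and $\alpha s$. Otherwise set $f_i^{\alpha\beta}(s)=0$.

By (G1), this function is supported in the ball of radius $r$ of $A$. The element $g$ and the coset determine $(\alpha,s,\beta)$. So (3) gives
$$\sum_{\alpha,\beta}\|f_i^{\alpha\beta}\|_2^2\le\mathrm{poly}(r)\|f_i\|_2^2.$$
By RD for $A$, the triples under consideration contribute at most
$$\sum_{\alpha,\beta,\gamma}\ \sum_{s_1s_2s_3=1}f_1^{\alpha\beta}(s_1)f_2^{\beta\gamma}(s_2)f_3^{\gamma\alpha}(s_3)\le\mathrm{poly}(r)\sum_{\alpha,\beta,\gamma}\|f_1^{\alpha\beta}\|_2\|f_2^{\beta\gamma}\|_2\|f_3^{\gamma\alpha}\|_2 .$$
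Now (5) gives the required bound.

**Triples that are not centred.** Choose a tight triangle for each such triple. By Lemma 13, it suffices to treat one type $\theta$.

Let $F_1(\alpha,\beta)$ be the maximum of $f_1(x^{-1}y)$ over the triples of type $\theta$ with $(\alpha_x,\alpha_y)=(\alpha,\beta)$, or $0$ if there are none. Define $F_2$ and $F_3$ in the same way for the other two sides.

By Proposition 14(b), $\|F_i\|_2^2\le\mathrm{poly}(r)\|f_i\|_2^2$. By Proposition 14(a), the triples of type $\theta$ contribute at most the left side of (5). This completes the proof of (4).

**From (4) to RD.** We finish with a standard spectral radius argument. By duality, (4) at radius $2r$ gives constants $C\ge1$ and $e\ge0$ such that
$$\|f*h\|_2\le Cr^e\|f\|_2\|h\|_2$$
whenever $f$ and $h$ are both supported in the ball of radius $r$.

Let $f$ be self-adjoint and supported in that ball, and put $b_j=\|f^{*2^j}\|_2$. Then $b_{j+1}\le C(2^jr)^eb_j^2$. Hence
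$$b_j^{1/2^j}\le\|f\|_2\prod_{i\ge0}\bigl(C(2^ir)^e\bigr)^{2^{-i-1}}=C(2r)^e\|f\|_2 .$$
The canonical trace on $C_r^*(G)$ is faithful, so $b_j^{1/2^j}\to\|\lambda(f)\|$.

A general $f$ is $h_1+ih_2$, where $h_1,h_2$ are self-adjoint, are supported in the same ball, and have $\ell^2$-norm at most $\|f\|_2$. Therefore
$$\|\lambda(f)\|\le2C(2r)^e\|f\|_2,$$
and $G$ has rapid decay. ∎

## References

[AS] K. Appel, P. Schupp, Artin groups and infinite Coxeter groups, *Invent. Math.* 72 (1983).

[B+] R. Blasco-García, M. Cumplido, D. Holt, R. Morris-Wright, S. Rees, Rewriting in Artin groups without $A_3$ or $B_3$ subdiagrams, arXiv:2412.12195.

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BHS] J. Behrstock, M. Hagen, A. Sisto, Hierarchically hyperbolic spaces II: combination theorems and the distance formula, *Pacific J. Math.* 299 (2019).

[BM] J. Behrstock, Y. Minsky, Centroids and the rapid decay property in mapping class groups, *J. London Math. Soc.* 84 (2011).

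[BMc] T. Brady, J. McCammond, Three-generator Artin groups of large type are biautomatic, *J. Pure Appl. Algebra* 151 (2000).

[Bo] B. Bowditch, Embedding median algebras in products of trees, *Geom. Dedicata* 170 (2014).

[CD] R. Charney, M. Davis, The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups, *J. Amer. Math. Soc.* 8 (1995).

[CHR] L. Ciobanu, D. Holt, S. Rees, Rapid decay and Baum–Connes for large type Artin groups, *Trans. Amer. Math. Soc.* 368 (2016); arXiv:1203.1198.

[CP] R. Charney, L. Paris, Convexity of parabolic subgroups in Artin groups, *Bull. London Math. Soc.* 46 (2014).

[CR] I. Chatterji, K. Ruane, Some geometric groups with rapid decay, *Geom. Funct. Anal.* 15 (2005).

[Cr] J. Crisp, Automorphisms and abstract commensurators of 2-dimensional Artin groups, *Geom. Topol.* 9 (2005).

[DS] C. Druţu, M. Sapir, Relatively hyperbolic groups with rapid decay property, *Int. Math. Res. Not.* (2005).

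[H] T. Haettel, Cubulation of some triangle-free Artin groups, arXiv:2003.09031.

[HMS] M. Hagen, A. Martin, A. Sisto, Extra-large type Artin groups are hierarchically hyperbolic, *Math. Ann.* 388 (2024); arXiv:2109.04387.

[HR] D. Holt, S. Rees, Artin groups of large type are shortlex automatic with regular geodesics, *Proc. London Math. Soc.* 104 (2012).

[J] P. Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups, *Trans. Amer. Math. Soc.* 317 (1990).

[L] V. Lafforgue, $K$-théorie bivariante pour les algèbres de Banach et conjecture de Baum–Connes, *Invent. Math.* 149 (2002).

[MM] J. Mairesse, F. Mathéus, Growth series for Artin groups of dihedral type, *Internat. J. Algebra Comput.* 16 (2006).

[MW] J. McCammond, D. Wise, Fans and ladders in small cancellation theory, *Proc. London Math. Soc.* 84 (2002).

[vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
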